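\documentclass[letterpaper,oneside,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[top=3cm,bottom=2cm,left=3cm,right=2cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{re}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{A priori bounds and threshold solutions at all energies\\ for the radial energy-critical cubic INLS}
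\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider radial $\dot H^1$ solutions of $i\partial_tu+\Delta u+|x|^{d-4}|u|^2u=0$ for $d=3,4$, with no restriction on the energy. We prove that every forward-global solution is bounded by a constant depending only on the norm of its data. Every solution either scatters, or resolves into ground states plus radiation, or has $\dot H^1$ norm tending to infinity in finite time. The second class contains the whole boundary of the scattering set and lies in countably many Lipschitz hypersurfaces. Thus generic data of any size lead to scattering or to finite-time blowup. The proofs rest on a monotonicity formula built from the mKdV Hamiltonian in the variable $\log|x|$.
\end{abstract}

\section{Introduction}

This paper concerns radial solutions of the focusing cubic equation
\begin{equation}\label{NLS}
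\begin{cases} i\partial_tu+\Delta u+|x|^{d-4}|u|^2u=0,\\[1mm] u|_{t=0}=u_0\in\dot H^1_{\rm rad}(\R^d),\end{cases}\qquad d\in\{3,4\}.
\end{equation}
For $d=3$ this is the inhomogeneous NLS (INLS) studied by Campos, Farah and Murphy \cite{CFM}. For $d=4$ it is the usual energy-critical NLS. In both cases the rescaling $f_\lambda=\lambda^{-\frac{d-2}2}f(\cdot/\lambda)$ leaves unchanged the $\dot H^1$ norm and the conserved energy
\[
E[u]=\tfrac12\int|\nabla u|^2\,dx-\tfrac14\int|x|^{d-4}|u|^4\,dx .
\]
The equation has a static solution, the \emph{ground state}, given by
\[
W(x)=(1+\tfrac12|x|)^{-1}\quad(d=3),\qquad W(x)=(1+\tfrac18|x|^2)^{-1}\quad(d=4).
\]

Below the energy $E[W]$ there is a dichotomy between scattering and blowup \cite{KM,CHL,GM}. At the energy $E[W]$ the two regimes are separated by solutions that converge to $W$. These were classified by Duyckaerts and Merle \cite{DM} for $d=4$ and in \cite{CFM} for $d=3$; see \cite{LYZ} for weaker singularities. For the power-type equation, Ma, Miao, Yang, Zhang and Zheng \cite{MMYZZ} recently removed the finite-mass hypothesis from the radial blowup results. Nakanishi and Roy \cite{NR} treated energies slightly above that of the ground state for the $3d$ quintic NLS.

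All of these works use the variational characterization of $W$, which gives no information at large energy. The basic questions there are whether a global solution can be unbounded, what separates scattering from blowup, and whether any other behavior is stable. Even for bounded solutions, soliton resolution for the energy-critical NLS is listed as open in \cite{JLX}. For the radial $3d$ energy-critical wave equation, Duyckaerts, Kenig and Merle \cite{DKM} classified all solutions and proposed that the bounded nonscattering ones form the boundary of the remaining two classes. Their method depends on finite speed of propagation.

We answer these questions for \eqref{NLS}. Write $T_+=T_+(u_0)$ for the forward lifespan. We say that $u$ \emph{scatters} if $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^1$ as $t\to\infty$. Our main estimate is the following.

\begin{teo}[A priori bounds]\label{T:bound}
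For each $A>0$ there is $C(A)<\infty$ with the following properties.
\begin{itemize}
\item[(i)] If $u$ is a radial solution on $[t_1,t_2]$ with $\|u(t_1)\|_{\dot H^1}\le A$ and $\|u(t_2)\|_{\dot H^1}\le A$, then
\[
\sup_{t_1\le t\le t_2}\|u(t)\|_{\dot H^1}\le C(A).
\]
\item[(ii)] If $u$ is a radial solution with $\|u_0\|_{\dot H^1}\le A$ and $T_+=\infty$, then $\sup_{t\ge0}\|u(t)\|_{\dot H^1}\le C(A)$.
\end{itemize}
\end{teo}

The constant in (i) does not depend on $t_2-t_1$. Thus a solution that has become very large can never return to moderate size. This allows us to describe every radial solution, with no boundedness hypothesis.

\begin{teo}[Classification of radial dynamics]\label{T:class}
The space $\dot H^1_{\rm rad}$ is the disjoint union of the following three sets.
\begin{itemize}
\item[$(\cS)$] The data whose solution scatters.
\item[$(\cB)$] The data for which there are $J\ge1$, scales $\lambda_j(t)>0$ and phases $\theta_j(t)$ such that
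\begin{equation}\label{res}
\Bigl\|u(t)-\sum_{j=1}^Je^{i\theta_j(t)}W_{\lambda_j(t)}-u^{\rm r}(t)\Bigr\|_{\dot H^1}\to0,\qquad \frac{\lambda_j(t)}{\lambda_{j+1}(t)}\to0\quad(1\le j\le J)
\end{equation}
as $t\to T_+$. If $T_+=\infty$, then $u^{\rm r}(t)=e^{it\Delta}u_+$ with $u_+\in\dot H^1$, and $\lambda_{J+1}(t):=\sqrt t$. If $T_+<\infty$, then $u^{\rm r}(t)\equiv u^*\in\dot H^1$, and $\lambda_{J+1}(t):=\sqrt{T_+-t}$.
\item[$(\cU)$] The data for which $T_+<\infty$ and $\|u(t)\|_{\dot H^1}\to\infty$ as $t\to T_+$.
\end{itemize}
If $d=3$, then $J=1$ for all data in $\cB$.
\end{teo}

The last theorem identifies $\cB$ as the threshold. A \emph{Lipschitz hypersurface} is a set of the form $\{w+\ell(w)e:w\perp e\}$, where $e$ is a unit vector of the real Hilbert space $\dot H^1_{\rm rad}$ and $\ell:e^\perp\to\R$ is Lipschitz.

\begin{teo}[The threshold at all energies]\label{T:thr}\leavevmode
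\begin{itemize}
\item[(i)] The set $\cS$ is open, and its boundary is contained in $\cB$.
\item[(ii)] The map $u_0\mapsto T_+(u_0)$ is continuous at every point of $\cU$. In particular, all radial data near such a point blow up in finite time.
\item[(iii)] The set $\cB$ is covered by countably many Lipschitz hypersurfaces. Hence it is meager, and it is null for every Gaussian measure of full support on $\dot H^1_{\rm rad}$. There is an open dense set of data each of which scatters or blows up in finite time.
\item[(iv)] For every $f\in\dot H^1_{\rm rad}\setminus\{0\}$ there is $\alpha>0$ with $\alpha f\in\cB$. If also $f\in L^2$, then all the scales $\lambda_1,\dots,\lambda_J$ of this solution tend to $0$.
\end{itemize}
\end{teo}

\begin{re}
By (iv), every nonzero radial test function has a multiple whose solution stays bounded in $\dot H^1$ and concentrates a ground state. We do not determine whether this happens in finite or infinite time. Theorems \ref{T:bound} and \ref{T:class} also imply the blowup of the solution $W^+$, which was expected in \cite[Remark 1.2]{CFM}; see Remark \ref{R:Wplus}.
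\end{re}

\begin{re}
Both the radial symmetry and the cubic power are essential to the argument. We make no claim about nonradial data or other powers.
\end{re}

In the variable $s=\log|x|$, equation \eqref{NLS} is the one-dimensional cubic NLS with its vector field multiplied by $e^{-2s}$. The unweighted equation is integrable \cite{ZS} and conserves the mKdV Hamiltonian. With the weight, this quantity becomes monotone, and it is constant only on static solutions; see \eqref{formal}.

The mKdV Hamiltonian is not defined on the energy space, so we replace it by a polynomial functional cut off at a frequency $\kappa$. This functional is still monotone, provided $\kappa$ is large in terms of the largest size that the solution attains. The main difficulty in Theorem \ref{T:bound} is that this size is exactly what we want to estimate. We overcome it by counting powers of $\kappa$. The total increase of the functional is $O_A(\kappa)$, and an excursion large enough to require the cutoff $\kappa$ costs more than that.

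Several ingredients have precedents. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} derived smoothing estimates from weighted conservation laws of the integrable NLS. Bounded monotone functions of the dilation generator appear in linear scattering theory \cite{So}. Lemma \ref{L:virial} follows the idea of \cite{MR,MMYZZ}. Lemma \ref{L:ode}(ii) uses a Bogomol'nyi-type factorization; a structure of this kind also limits the number of bubbles in \cite{KKO}. Section \ref{S:thr} uses invariant cones \cite{BJ}; compare \cite{KNS} for the wave equation. The passage from a priori bounds to threshold solutions is classical for the heat equation \cite{Gi,NST}.

Section \ref{S:log} sets up the equation in the variable $s$, and Section \ref{S:mon} proves the monotonicity formula. Theorems \ref{T:bound}, \ref{T:class} and \ref{T:thr} are proved in Sections \ref{S:bound}, \ref{S:conv} and \ref{S:thr}, respectively.

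\section{The Equation in Logarithmic Variables}\label{S:log}

\subsection{Notation and local theory}

Put $\nu=\frac{d-2}2\in\{\frac12,1\}$ and $u(t,x)=|x|^{-\nu}\phi(t,\log|x|)$. Then \eqref{NLS} becomes
\begin{equation}\label{eq}
\phi_t=ie^{-2s}\cE(\phi),\qquad \cE(\phi)=\phi_{ss}+N(\phi),\qquad N(\phi)=(|\phi|^2-\nu^2)\phi .
\end{equation}
We identify $u$ with $\phi$ and drop the factor $|\mathbb S^{d-1}|$ from all integrals. Thus $\dot H^1_{\rm rad}(\R^d)$ becomes $H^1(\R)$, with
\[
\|\phi\|_{H^1}^2=\int|\phi_s|^2+\nu^2|\phi|^2\,ds,\qquad E=\tfrac12\|\phi\|_{H^1}^2-\tfrac14\int|\phi|^4\,ds,\qquad \|\phi\|_{L^2}=\||x|^{-1}u\|_{L^2}.
\]
With $\la f,g\ra=\Re\int\bar fg\,ds$ we have
\begin{equation}\label{pair}
\la\cE(\phi),\phi\ra=\|\phi\|_{H^1}^2-4E .
\end{equation}

Scaling by $\lambda$ is translation by $\log\lambda$, and $W$ corresponds to a translate $Q$ of $\sqrt2\,\nu\operatorname{sech}(\nu s)$. The nonzero $H^1$ solutions of $\cE(\psi)=0$ are the functions $e^{i\theta}Q(\cdot-\sigma)$. Indeed, for such a solution $\Im(\bar\psi\psi_s)$ and $|\psi_s|^2-\nu^2|\psi|^2+\frac12|\psi|^4$ are constant, hence zero.

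We write $\partial=\partial_s$ and $D=-i\partial$. We will often use the rule
\[
e^{\pm s}a(D)e^{\mp s}=a(D\pm i),
\]
valid when $a$ is holomorphic and of polynomial growth on the closed strip between $\R$ and $\R\pm i$.

For a time interval $I$, define
\[
\|\phi\|_{X(I)}=\|\phi\|_{L^\infty_tH^1}+\|e^{-s}(\partial-\nu)\phi\|_{L^2_tL^2},\qquad \|\phi\|_{Z(I)}=\|e^{-s/3}\phi\|_{L^6_tH^1}.
\]
The second term of the $X$ norm is $\||x|^{-1}\nabla u\|_{L^2_{t,x}}$. Since $\nu>\frac13$, we have $e^{-s/3}\phi=(\partial+\frac13-\nu)^{-1}e^{-s/3}(\partial-\nu)\phi$. H\"older's inequality then gives $\|\phi\|_Z\lesssim\|\phi\|_X$. As $H^1(\R)$ is an algebra,
\begin{equation}\label{tri}
\|e^{-s}\phi_1\phi_2\phi_3\|_{L^2_tH^1}\lesssim\|\phi_1\|_Z\|\phi_2\|_Z\|\phi_3\|_Z .
\end{equation}

The smoothing estimates of Kato and Yajima \cite{KY} state that, for $d\geq 3$, the solution of $iv_t+\Delta v=F$ satisfies $\|v\|_{L^\infty_tL^2_x}+\||x|^{-1}v\|_{L^2_{t,x}}\lesssim\|v(t_0)\|_{L^2}+\||x|F\|_{L^2_{t,x}}$. Applied to the gradient, they give
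\begin{equation}\label{kato}
\|\zeta\|_{X(I)}\lesssim\|\zeta(t_0)\|_{H^1}+\|e^{-s}g\|_{L^2_tH^1}\qtq{when} ie^{2s}\zeta_t+(\partial^2-\nu^2)\zeta=g .
\end{equation}

By \eqref{tri}, \eqref{kato} and contraction, \eqref{eq} has a unique maximal solution that belongs to $C_tH^1\cap X(I)$ for each compact $I$ in its lifespan. If $\|e^{it\Delta}u_0\|_{Z(I)}$ is small, the solution exists on $I$, and it scatters if $I=[0,\infty)$. This has the following standard consequences.
\begin{itemize}
\item The set $\cS$ is open and contains $0$.
\item If $T_+<\infty$, then $u(t)$ has no strong limit as $t\to T_+$.
\item The function $T_+$ is lower semicontinuous, and solutions depend smoothly on their data on compact time intervals. Each time-$t$ map is a diffeomorphism between open sets.
\end{itemize}
These solutions coincide with the usual ones \cite{KM,GM}. Indeed, for the latter the gradient of the nonlinearity lies locally in $L^2_tL_x^{2d/(d+2)}$, so they belong to $X$ by the Lorentz form of the endpoint Strichartz estimate \cite{KT}. In particular the energy is conserved, and so is the mass when it is finite.

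\subsection{The evolution of $\cE$}

Let $\phi$ be a solution on a compact interval, and set
\[
\cE=\cE(\phi),\qquad y=e^{-s}\cE=(\partial+1+\nu)e^{-s}(\partial-\nu)\phi+e^{-s}|\phi|^2\phi .
\]
By \eqref{tri} we have $y\in L^2_tH^{-1}$, and $y$ depends continuously on $\phi\in X$. With $N'(\phi)v=(2|\phi|^2-\nu^2)v+\phi^2\bar v$, equation \eqref{eq} gives
\begin{equation}\label{eqE}
e^s\phi_t=iy,\qquad e^s\cE_t=i(\partial-1)^2y+f,\qquad f:=N'(\phi)(iy)\in L^2_tH^{-1}.
\end{equation}
Testing the first identity against $\chi\in C_c^\infty(\R)$, we obtain, for $t<t'$ and $\sigma\in\R$,
\begin{equation}\label{weak}
|\la\phi(t')-\phi(t),\chi(\cdot-\sigma)\ra|\le C_\chi\, e^{-\sigma}(t'-t)^{\frac12}\Bigl(\int_t^{t'}\|y\|_{H^{-1}}^2\,d\tau\Bigr)^{\frac12}.
\end{equation}

The next lemma introduces a function that vanishes on ground states and solves the free equation up to an error controlled by $y$.

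\begin{lemma}\label{L:zeta}
The function $\zeta=(\partial+2)^{-1}(\partial-\nu)^{-1}\cE\in C_tH^1$ solves the linear equation in \eqref{kato}, with
\[
\|e^{-s}g\|_{H^1}\lesssim(1+\|\phi\|_{H^1}^2)\|y\|_{H^{-1}} .
\]
\end{lemma}

\begin{proof}
Conjugating the multipliers and using \eqref{eqE}, we find
\begin{equation}\label{gform}
e^{-s}g=\Bigl[\frac{\partial+1+\nu}{\partial+3}-\frac{(\partial-1)^2}{(\partial+1)(\partial-1-\nu)}\Bigr]y+\frac{i}{(\partial+1)(\partial-1-\nu)}f .
\end{equation}
At high frequency both fractions in the bracket equal $1+(\nu-2)\partial^{-1}+O(\partial^{-2})$. So the bracket maps $H^{-1}$ to $H^1$. Also $\|f\|_{H^{-1}}\lesssim(1+\|\phi\|_{H^1}^2)\|y\|_{H^{-1}}$, which proves the bound.

The corresponding function on $\R^d$ lies in $C_t\dot H^1$ and solves the inhomogeneous Schr\"odinger equation away from the origin, with forcing in $L^2_{t,x}$. A point has zero $H^1$ capacity, so the equation holds on $\R^d$.
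\end{proof}

\begin{lemma}\label{L:quad}
Let $b$ be real on $\R$ and holomorphic near the strip $|\Im\xi|\le1$, and put $m(\xi)=\xi^2b(\xi)$. Suppose that $|b|+|m'|\lesssim(1+|\xi|)^{-2}$ on the strip. Then, in the integrated sense,
\[
\frac{d}{dt}\,\frac12\la b(D)\cE,\cE\ra=-\int\Im m(\xi-i)\,|\hat y(\xi)|^2\,d\xi+\la b(D-i)y,f\ra .
\]
\end{lemma}

\begin{proof}
If $y$ and $f$ are smooth and rapidly decaying, \eqref{eqE} shows that the derivative equals $-\la m(D-i)y,iy\ra+\la b(D-i)y,f\ra$. This is the stated formula.

In general, approximate the data of $\zeta$ and the forcing $g$ by test functions, in the norms on the right of \eqref{kato}. The resulting solutions $\zeta_n$ correspond to radial Schwartz functions on $\R^d$, and they converge to $\zeta$ in $X$. Put $\cE_n=(\partial+2)(\partial-\nu)\zeta_n$ and $y_n=e^{-s}\cE_n$, and define $f_n$ by the second identity in \eqref{eqE}. Then $y_n=(\partial+3)e^{-s}(\partial-\nu)\zeta_n$ is a Schwartz function of $s$, and so is $f_n$.

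We have $\cE_n\to\cE$ in $C_tH^{-1}$ and $y_n\to y$ in $L^2_tH^{-1}$. By \eqref{gform}, also $f_n\to f$ in $L^2_tH^{-1}$. Since $\Im m(\xi-i)=-\Re\int_0^1m'(\xi-i\theta)\,d\theta=O((1+|\xi|)^{-2})$, every term passes to the limit.
\end{proof}

\subsection{Two ODE inequalities}

We will need to know that a function cannot be large unless it is far from being static.

\begin{lemma}\label{L:ode}
Let $\psi\in H^2(\R)$ and $\omega=\|e^{-s}\cE(\psi)\|_{L^2}<\infty$.
\begin{itemize}
\item[(i)] For all $s$ we have $|\psi(s)|^2\le2\nu^2+e^s\omega$.
\item[(ii)] If $\nu=\frac12$ and $\int_{-\infty}^\sigma|\psi|^2\,ds\ge\frac52$, then $e^\sigma\omega\ge\frac15$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $Y^2=|\psi_s|^2+\frac12(|\psi|^2-\nu^2)^2$. Then $(Y^2)_s=2\Re(\bar\psi_s\cE(\psi))$, so $|Y_s|\le|\cE(\psi)|$. Since $Y(-\infty)=\nu^2/\sqrt2$, Cauchy--Schwarz gives $\sqrt2\,Y(s)\le\nu^2+e^s\omega$. This implies the claim.

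(ii) Define
\[
a=\nu-\tfrac12\int_{-\infty}^s|\psi|^2,\qquad z=\psi_s-a\psi,\qquad k=\nu^2-a^2-\tfrac12|\psi|^2 .
\]
Differentiation gives $z_s+az=\cE(\psi)+k\psi$ and $k_s=-\Re(\bar\psi z)$. Hence $Y^2=|z|^2+k^2$ satisfies
\[
\tfrac12(Y^2)_s=\Re(\bar z\,\cE(\psi))-a|z|^2,\qquad Y(-\infty)=0 .
\]
Near $-\infty$ we have $a\ge0$, so $Y=O(e^s)$ there. By hypothesis there is a first point $\sigma_0\le\sigma$ at which $a=-\frac34$. To its left $Y_s\le\frac34Y+|\cE(\psi)|$, and therefore
\[
Y(\sigma_0)\le\int_{-\infty}^{\sigma_0}e^{\frac34(\sigma_0-s)}|\cE(\psi)|\,ds\le\sqrt2\,e^{\sigma_0}\omega .
\]
On the other hand, $k(\sigma_0)\le\frac14-\frac9{16}=-\frac5{16}$.
\end{proof}

\section{Monotonicity Theory}\label{S:mon}

For $\psi\in H^2(\R)$, let $p=\Im(\bar\psi\psi_s)$ and
\[
\cM(\psi)=\int\tfrac12\Im(\bar\psi_s\psi_{ss})+\bigl(\tfrac{\nu^2}2-\tfrac34|\psi|^2\bigr)p\,ds .
\]
This is the mKdV Hamiltonian plus a multiple of the momentum. Integration by parts gives $\nabla\int|\psi|^2p\,ds=-4i|\psi|^2\psi_s$, and we have $2ip\psi=|\psi|^2\psi_s-\psi^2\bar\psi_s$. Hence, for $\psi\in H^3$,
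\begin{equation}\label{grad}
\nabla\cM(\psi)=i\bigl(\psi_{sss}-\nu^2\psi_s+3|\psi|^2\psi_s\bigr)=i\bigl(\partial\cE(\psi)+2ip\psi\bigr),\qquad p_s=\Im(\bar\psi\,\cE(\psi)).
\end{equation}
For a smooth, decaying solution of \eqref{eq} it follows that
\begin{equation}\label{formal}
\frac{d}{dt}\cM(\phi)=\int e^{-2s}\,\partial\bigl(\tfrac12|\cE|^2+p^2\bigr)\,ds=\int e^{-2s}\bigl(|\cE|^2+2p^2\bigr)\,ds .
\end{equation}

We now construct a version of \eqref{formal} in the energy space. For $\kappa\ge4$ let
\[
P=(1-\kappa^{-2}\partial^2)^{-1},\qquad \|v\|_k=\|P^{-k/2}v\|_{L^2}\quad(k=-1,0,1).
\]
We smooth $\phi$ in a way that leaves static solutions unchanged:
\begin{equation}\label{psi}
h=\kappa^{-2}P\cE(\phi),\qquad \psi=\phi+h=P\bigl(\phi+\kappa^{-2}N(\phi)\bigr)\in H^3 .
\end{equation}
Finally, we define
\[
\cF_\kappa(\phi)=\cM(\psi)+\tfrac12\la b(D)\cE,\cE\ra,\qquad b(\xi)=\frac{5\kappa\arctan(\xi/\kappa)}{\kappa^2+\xi^2},\qquad \cD=\|y\|_{-1}^2\ge\|y\|_{H^{-1}}^2 .
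\]
Here $H^{-1}$ carries the norm with weight $(1+\xi^2)^{-1}$.

The functional $\cF_\kappa$ is continuous on $H^1$. If $\|\phi\|_{H^1}\le A$, then $\|\psi\|_{H^1}+\|\cE\|_{H^{-1}}\lesssim_A1$ and $\|\psi\|_{H^2}\lesssim_A\kappa$. Therefore
\begin{equation}\label{Fbound}
|\cF_\kappa(\phi)|\lesssim_A\kappa .
\end{equation}

\begin{prop}[Monotonicity]\label{P:mon}
There is an absolute constant $\delta\in(0,\frac14]$ with the following property. Let $\phi$ be a solution on an interval $I$, with $\|\phi(t)\|_{L^\infty}\le\eta$ and $\|\phi(t)\|_{H^1}\le G$ on $I$. Suppose that
\begin{equation}\label{kappa}
1+\eta^2+\kappa^{-\frac12}\eta G\le\delta\kappa .
\end{equation}
Then, almost everywhere on $I$ and with absolute implicit constants,
\begin{gather}
\frac d{dt}\cF_\kappa(\phi)\ge\tfrac12\cD,\qquad \Bigl|\frac d{dt}\|\cE\|_{-1}^2\Bigr|\lesssim\kappa\cD,\label{mono}\\
\|e^{-s}\cE(\psi)\|_{L^2}+\|e^s\psi_t\|_{L^2}+\|e^{-s}h\|_{L^2}\lesssim\cD^{\frac12},\qquad \|\cE(\psi)\|_{L^2}\lesssim\|\cE\|_{-1}.\label{aux}
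\end{gather}
The two functions differentiated in \eqref{mono} are locally absolutely continuous.
\end{prop}

\begin{proof}
\textbf{Step 1: the smoothed function.} The operator $P$ is convolution with a probability density. By \eqref{psi} and \eqref{kappa}, each function $\phi+\theta h$ with $0\le\theta\le1$ is bounded by $2\eta$, and its derivative has $L^2$ norm at most $2G$. Since $\|v\|_{L^\infty}\lesssim\kappa^{1/2}\|v\|_1$, we have
\[
\|av\|_1\lesssim\bigl(\|a\|_{L^\infty}+\kappa^{-\frac12}\|a_s\|_{L^2}\bigr)\|v\|_1 .
\]
Applying this to the coefficients of $N'$, and using duality for $k=-1$, we obtain
\begin{equation}\label{mult}
\|N'(\phi+\theta h)v\|_k\lesssim\bigl(1+\eta^2+\kappa^{-\frac12}\eta G\bigr)\|v\|_k\le\delta\kappa\|v\|_k,\qquad k=-1,0,1.
\end{equation}

Let $P_\pm=e^{\pm s}Pe^{\mp s}$. The symbol of $P_\pm$ is $(1+\kappa^{-2}(\xi\pm i)^2)^{-1}$, so
\[
\|P_\pm v\|_1\lesssim\|v\|_{-1},\qquad \|(P_+-P_-)v\|_1\lesssim\kappa^{-1}\|v\|_{-1}.
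\]
From $\cE+h_{ss}=\kappa^2h$ and \eqref{psi} we get
\begin{equation}\label{Epsi}
\cE(\psi)=\kappa^2h+\int_0^1N'(\phi+\theta h)h\,d\theta,\qquad e^s\psi_t=P_+\bigl(1+\kappa^{-2}N'(\phi)\bigr)e^s\phi_t .
\end{equation}
Now $e^{-s}h=\kappa^{-2}P_-y$ and $e^s\phi_t=iy$. Thus \eqref{mult} yields
\begin{equation}\label{err}
\tilde y:=e^{-s}\cE(\psi)=P_-y+r_1,\qquad e^s\psi_t=i(P_+y+r_2),\qquad \|r_1\|_1+\|r_2\|_1\lesssim\delta\kappa^{-1}\cD^{\frac12}.
\end{equation}
These formulas also prove \eqref{aux}.

\textbf{Step 2: the derivative of $\cM(\psi)$.} Put $j=e^{-s}\Im(\bar\psi\psi_s)$. By \eqref{grad}, $j=(\partial+1)^{-1}\Im(\bar\psi\tilde y)\in H^1$, and
\begin{equation}\label{dM}
\frac d{dt}\cM(\psi)=\bigl\la(\partial+1)\tilde y+2ij\psi,\;-ie^s\psi_t\bigr\ra .
\end{equation}
To justify the chain rule, mollify $\phi$ in time, form $\psi$ from the mollified function, and pass to the limit. This is permitted because, by \eqref{Epsi}, both factors in \eqref{dM} depend continuously in $L^2_{t,s}$ on $\phi\in X$ and $e^s\phi_t\in L^2_tH^{-1}$.

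By \eqref{err}, $\|-ie^s\psi_t-\tilde y\|_{L^2}\lesssim\kappa^{-1}\cD^{1/2}$. Moreover $\la ij\psi,\tilde y\ra=\int j(j_s+j)\,ds=\|j\|_{L^2}^2$. So the term containing $j$ contributes at least
\[
2\|j\|_{L^2}^2-C\eta\kappa^{-1}\|j\|_{L^2}\cD^{\frac12}\ge-C\eta^2\kappa^{-2}\cD\ge-C\delta\cD .
\]
For the other term, $\|(\partial+1)v\|_{L^2}\lesssim\kappa\|v\|_1$ and \eqref{err} give
\[
\la(\partial+1)\tilde y,P_+y+r_2\ra=\la(\partial+1)P_-y,P_+y\ra+O(\delta\cD).
\]
The symbols of $P_+$ and $P_-$ are complex conjugates of one another. By Plancherel, we conclude that
\begin{equation}\label{low}
\frac d{dt}\cM(\psi)\ge-\int\Im m_1(\xi-i)\,|\hat y|^2\,d\xi-C\delta\cD,\qquad m_1(\xi)=\frac{\xi}{(1+\xi^2/\kappa^2)^2}.
\end{equation}

\textbf{Step 3: the quadratic correction.} We apply Lemma \ref{L:quad}. We have $\|b(D-i)y\|_1\lesssim\kappa^{-1}\cD^{1/2}$ and, by \eqref{mult}, $\|f\|_{-1}\lesssim\delta\kappa\cD^{1/2}$. Adding the result to \eqref{low} gives
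\[
\frac d{dt}\cF_\kappa\ge-\int\Im\bigl[\kappa\,\mu\bigl(\tfrac{\xi-i}\kappa\bigr)\bigr]|\hat y|^2\,d\xi-C\delta\cD,\qquad \mu(x)=\frac x{(1+x^2)^2}+\frac{5x^2\arctan x}{1+x^2}.
\]
For real $x$,
\[
\mu'(x)\ge\frac{1-3x^2}{(1+x^2)^3}+\frac{5x^2}{(1+x^2)^2}=\frac{1+2x^2+5x^4}{(1+x^2)^3}\ge\frac1{1+x^2}.
\]
Also $|\mu''(x+i\theta)|\lesssim(1+x^2)^{-1}$ for $|\theta|\le\frac14$. With $x=\xi/\kappa$, it follows that
\[
-\Im\bigl[\kappa\,\mu\bigl(\tfrac{\xi-i}\kappa\bigr)\bigr]=\Re\int_0^1\mu'\bigl(x-\tfrac{i\theta}\kappa\bigr)\,d\theta\ge\frac{1-C\kappa^{-1}}{1+x^2}.
\]
Since $\kappa^{-1}\le\delta$, we obtain $\frac d{dt}\cF_\kappa\ge(1-C\delta)\cD$. This is the first inequality in \eqref{mono} once $\delta$ is small.

For the second, apply Lemma \ref{L:quad} with $b(D)$ replaced by $P$. The corresponding symbol $m=\xi^2(1+\xi^2/\kappa^2)^{-1}$ satisfies $|\Im m(\xi-i)|\lesssim\kappa(1+x^2)^{-1}$, and $|\la P_-y,f\ra|\lesssim\delta\kappa\cD$.
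\end{proof}

\section{A Priori Bounds}\label{S:bound}

\subsection{Solutions controlled at two times}

\begin{proof}[Proof of Theorem \ref{T:bound}(i)]
Let $\eta$ and $G$ be the maxima of $\|\phi(t)\|_{L^\infty}$ and $\|\phi(t)\|_{H^1}$ over $[t_1,t_2]$. Let $\kappa$ be the unique positive number for which \eqref{kappa} is an equality:
\begin{equation}\label{keq}
\delta\kappa=1+\eta^2+\kappa^{-\frac12}\eta G .
\end{equation}
We claim that
\begin{equation}\label{claim}
G\lesssim_A\kappa\qtq{and}\eta\lesssim_A\kappa^{\frac25}.
\end{equation}
Granting this, \eqref{keq} gives $\kappa\lesssim_A1+\kappa^{4/5}+\kappa^{9/10}$. Hence $\kappa\lesssim_A1$, and then $G\lesssim_A1$, as required.

\textbf{Step 1: the bound on $G$.} Integrate the first inequality in \eqref{mono}, and use \eqref{Fbound} at $t_1$ and $t_2$. This gives
\begin{equation}\label{budget}
\int_{t_1}^{t_2}\cD\,dt\lesssim_A\kappa .
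\end{equation}
Since $\|\cE(t_1)\|_{-1}\le\kappa\|\cE(t_1)\|_{H^{-1}}\lesssim_A\kappa$, the second inequality in \eqref{mono} now gives
\begin{equation}\label{Ebound}
\sup_{[t_1,t_2]}\|\cE\|_{-1}\lesssim_A\kappa .
\end{equation}
By \eqref{pair} and conservation of energy,
\[
\|\phi(t)\|_{H^1}^2-4E\le\|\cE\|_{-1}\|\phi\|_1\lesssim_A\kappa\|\phi(t)\|_{H^1}.
\]
Thus $G\lesssim_A\kappa$.

\textbf{Step 2: the bound on $\eta$.} We may assume that $\eta$ is large in terms of $A$ and that $\kappa\le\eta^{5/2}$, since otherwise there is nothing to prove. By \eqref{Ebound},
\[
\|h\|_{L^\infty}\lesssim\kappa^{\frac12}\|h\|_1=\kappa^{-\frac32}\|\cE\|_{-1}\lesssim_A1 .
\]
Hence $|\psi(t_1,\cdot)|<\frac\eta2$ everywhere, while $|\psi(t_0,s_0)|\ge\frac34\eta$ at some point $(t_0,s_0)$.

Let $w=(|\psi|-\frac\eta2)_+$. As $\psi\in C_tH^1$, this function is supported in a fixed compact set. At any point where $w>0$, Lemma \ref{L:ode}(i) and \eqref{aux} give $e^{-s}\lesssim\eta^{-2}\cD^{1/2}$. Using \eqref{aux} once more,
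\[
\frac d{dt}\|w\|_{L^2}\le\|\psi_t\|_{L^2(\{w>0\})}\lesssim\eta^{-2}\cD^{\frac12}\|e^s\psi_t\|_{L^2}\lesssim\eta^{-2}\cD .
\]
Since $w(t_1)=0$, \eqref{budget} implies
\begin{equation}\label{wup}
\|w(t_0)\|_{L^2}\lesssim_A\kappa\eta^{-2}.
\end{equation}

For a lower bound, recall that $|\psi|\le2\eta$ and $\psi_{ss}=\cE(\psi)-N(\psi)$. By \eqref{aux} and \eqref{Ebound}, $\|\cE(\psi)\|_{L^2}\lesssim_A\kappa$. So on any interval $K$ of length $\eta^{-1}$,
\[
\|\psi_s\|_{L^\infty(K)}\lesssim\eta\|\psi\|_{L^\infty}+\int_K|\psi_{ss}|\,ds\lesssim_A\eta^2+\eta^{-\frac12}\kappa\lesssim\eta^2 .
\]
Thus $w(t_0,\cdot)\ge\frac\eta8$ on an interval of length $\gtrsim_A\eta^{-1}$ around $s_0$, and $\|w(t_0)\|_{L^2}\gtrsim_A\eta^{1/2}$. Comparing with \eqref{wup}, we get $\eta^{5/2}\lesssim_A\kappa$. This proves \eqref{claim}.
\end{proof}

\subsection{Global solutions}

To apply part (i) to a global solution, we need late times at which its norm is controlled. These come from a localized virial estimate that does not use the mass.

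Fix a smooth, compactly supported function $a\ge0$ on $[0,\infty)$ with $a(r)=r^2$ for $r\le1$ and $a''\le2$. Set
\[
a_R=R^2a(\cdot/R),\qquad V_R(t)=\int a_R(|x|)|u(t,x)|^2\,dx,\qquad \eps_R=\sup_{\rho\ge R}\bigl(\rho^{-4}V_\rho(0)+\rho^{-2}|V_\rho'(0)|\bigr).
\]
The quantities $\rho^{-4}V_\rho$ and $\rho^{-2}V'_\rho$ are the integrals of $|\phi|^2$ and $\Im(\bar\phi\phi_s)$ against fixed weights translated by $\log\rho$. These weights are bounded and vanish at $\pm\infty$. Hence $\eps_R\to0$ as $R\to\infty$, and $\eps_R$ is continuous in $u_0$.

\begin{lemma}\label{L:virial}
There is an absolute constant $\mu_0\in(0,1)$ with the following property. Let $B=32|E|+1$ and $c=(\mu_0/B)^{1/2}$. If $\eps_R\le\mu_0/4$, then
\[
7\int_0^t(t-\tau)\|\phi(\tau)\|_{H^1}^2\,d\tau\le\eps_RR^4+\tfrac12Bt^2\qtq{for all}0\le t<T_+\ \text{ with }\ t\le cR^2 .
\]
\end{lemma}

\begin{proof}
The function $\mu(t)=\sup_{\rho\ge R}\rho^{-4}V_\rho(t)$ is continuous. For $\sigma\ge\log R$ we have $\int_\sigma^{\sigma+1}|\phi|^2\lesssim\mu$. Sobolev embedding on unit intervals then gives $\int_{\log R}^\infty|\phi|^4\lesssim\mu\|\phi\|_{H^1}^2$.

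The localized virial identity for radial solutions reads
\[
V_\rho''=\int4a_\rho''|u_r|^2-(\Delta^2a_\rho)|u|^2-\bigl(a_\rho''+\tfrac3ra_\rho'\bigr)|x|^{d-4}|u|^4\,dx .
\]
Therefore, for $\rho\ge R$,
\[
V_\rho''\le32E-8\|\phi\|_{H^1}^2+C\mu\bigl(1+\|\phi\|_{H^1}^2\bigr).
\]
Choose $\mu_0$ with $C\mu_0\le1$. As long as $\mu\le\mu_0$, we have $V_\rho''\le B-7\|\phi\|_{H^1}^2$. For $t\le cR^2$, integrating twice gives
\[
V_\rho(t)+7\int_0^t(t-\tau)\|\phi(\tau)\|_{H^1}^2\,d\tau\le\eps_R\rho^4+\tfrac12Bt^2 .
\]
In particular $\mu(t)\le\frac34\mu_0$. By continuity, $\mu\le\mu_0$ holds throughout the stated range of $t$. Now take $\rho=R$ and use $V_R\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:bound}(ii)]
In Lemma \ref{L:virial}, take $t=cR^2$, divide by $t^2$, and let $R\to\infty$. We obtain $\liminf_{t\to\infty}\|\phi(t)\|_{H^1}^2\le B/7\lesssim_A1$. Now apply part (i) on intervals $[0,t_n]$, where $t_n\to\infty$ is a sequence realizing the lower limit.
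\end{proof}

\section{Convergence of Bounded Solutions}\label{S:conv}

We use the standard description of Palais--Smale sequences \cite{Li,St}. Suppose $v_n$ is bounded in $H^1(\R)$ and $\cE(v_n)\to0$ in $H^{-1}$. Then, along a subsequence and for some $J\ge0$,
\begin{equation}\label{PS}
\Bigl\|v_n-\sum_{j=1}^Je^{i\theta_j}Q(\cdot-\sigma_{j,n})\Bigr\|_{H^1}\to0,\qquad \sigma_{j+1,n}-\sigma_{j,n}\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:class}]
If $\liminf_{t\to T_+}\|u(t)\|_{\dot H^1}=\infty$, then $T_+<\infty$ by Theorem \ref{T:bound}(ii), and $u_0\in\cU$. Otherwise $u$ is bounded on $[0,T_+)$ by Theorem \ref{T:bound}(i). In that case fix $\kappa$ satisfying \eqref{kappa} on this whole interval. By \eqref{Fbound} and \eqref{mono},
\begin{equation}\label{diss}
\int_0^{T_+}\|y\|_{H^{-1}}^2\,dt\le\int_0^{T_+}\cD\,dt<\infty .
\end{equation}

\textbf{Step 1: the radiation.} By Lemma \ref{L:zeta}, \eqref{kato} and \eqref{diss}, $e^{-it\Delta}\zeta(t)$ is Cauchy in the energy space as $t\to T_+$. We use this to construct a bounded continuous family $v(t)\in H^1$ with $\cE(v(t))\to0$ in $H^{-1}$.

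If $T_+=\infty$, call the limit $u_+$ and put $v=\phi-\zeta$. By density and dispersive decay, $\||x|^{-1}e^{it\Delta}u_+\|_{L^2}\to0$. That is, $\|\zeta(t)\|_{L^2}\to0$. Since $\cE(\phi)=(\partial+2)(\partial-\nu)\zeta$,
\[
\cE(v)=(2-\nu)(\partial-\nu)\zeta+|v|^2v-|\phi|^2\phi .
\]
Hence $\|\cE(v)\|_{H^{-1}}\lesssim_u\|\zeta\|_{L^2}\to0$.

If $T_+<\infty$, then $\zeta(t)$ converges in $H^1$, so $\cE(\phi(t))$ converges in $H^{-1}$. By \eqref{weak}, $\phi(t)$ converges weakly in $H^1$, and thus locally uniformly, to some $\phi^*$. The limit of $\cE(\phi(t))$ must then be $\cE(\phi^*)$. Put $v=\phi-\phi^*$. We have
\[
|\cE(v)-\cE(\phi)+\cE(\phi^*)|\lesssim_u|\phi^*||v|,
\]
which tends to $0$ in $L^2$ by dominated convergence. So again $\cE(v)\to0$ in $H^{-1}$. We let $u^*$ be the function corresponding to $\phi^*$.

\textbf{Step 2: the bubbles.} We may apply \eqref{PS} to $v(t_n)$ for any sequence $t_n\to T_+$. Hence the distance from $\|v(t)\|_{H^1}^2/\|Q\|_{H^1}^2$ to the integers tends to $0$. By continuity, this ratio converges to an integer $J\ge0$, which is therefore the number of bubbles along every sequence.

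It follows that there are $\theta_j(t)$ and $\sigma_j(t)=\log\lambda_j(t)$ for which the first limit in \eqref{res} holds and $\lambda_j/\lambda_{j+1}\to0$ for $j<J$. If $J=0$ and $T_+=\infty$, the solution scatters. The case $J=0$, $T_+<\infty$ cannot occur, since $u(t)$ would then converge strongly. From now on $J\ge1$. Then $\|\phi(t)\|_{L^2}\not\to0$, so $u$ does not scatter.

\textbf{Step 3: the largest scale.} Suppose that $\lambda_J(t_n)\ge c\lambda_{J+1}(t_n)$ for some $c>0$ and $t_n\to T_+$. Write $\sigma_n=\sigma_J(t_n)$. Along a subsequence, $v(t_n,\cdot+\sigma_n)\rightharpoonup e^{i\theta}Q$.

If $T_+<\infty$, use \eqref{weak} with $t=t_n$, $t'\to T_+$ and $\sigma=\sigma_n$. By \eqref{diss} we get $v(t_n,\cdot+\sigma_n)\rightharpoonup0$, a contradiction.

If $T_+=\infty$, then $\sigma_n\to\infty$. So $\phi(t,\cdot+\sigma_n)\rightharpoonup0$ for each fixed $t$, whereas $\phi(t_n,\cdot+\sigma_n)\rightharpoonup e^{i\theta}Q$. Using \eqref{weak} with $t'=t_n$ gives
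\[
|\la e^{i\theta}Q,\chi\ra|\le C_\chi c^{-1}\Bigl(\int_t^\infty\cD\,d\tau\Bigr)^{\frac12}
\]
for every $t$ and $\chi$. This is again a contradiction, and \eqref{res} is proved.

\textbf{Step 4: one bubble when $d=3$.} Here $\int Q^2\,ds=2$. Suppose that $J\ge2$. The radiation tends to $0$ in $L^2$ near each bubble: if $T_+=\infty$ this follows from Step 1, and if $T_+<\infty$ it holds because $\sigma_J\to-\infty$. Hence there is a constant $L$ such that
\[
\int_{-\infty}^{\sigma_J(t)+L}|\phi(t)|^2\,ds\ge3\qtq{for all $t$ near} T_+ .
\]
By \eqref{aux}, the $L^2$ norm of $h=\psi-\phi$ on the same half-line is $O(\lambda_J\cD^{1/2})$. So either $\lambda_J\cD^{1/2}\gtrsim1$, or $\psi$ satisfies the hypothesis of Lemma \ref{L:ode}(ii) with $\sigma=\sigma_J+L$. In the latter case that lemma and \eqref{aux} give the same conclusion. Thus
\[
\cD(t)\gtrsim\lambda_J(t)^{-2}\ge\lambda_{J+1}(t)^{-2}
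\]
for almost all $t$ near $T_+$. The right side is $t^{-1}$ or $(T_+-t)^{-1}$, which contradicts \eqref{diss}.
\end{proof}

\begin{re}\label{R:Wplus}
A radial solution with $E[u]=E[W]$ and $\|u_0\|_{\dot H^1}>\|W\|_{\dot H^1}$ cannot be global in both time directions. For $d=4$ this is proved in \cite{MMYZZ}. For $d=3$ it shows that the solution $W^+$ of \cite{CFM} blows up in finite negative time.

Indeed, suppose that $u$ is global. By the sharp Sobolev inequality, $\|u(t)\|_{\dot H^1}^2>\|W\|_{\dot H^1}^2=4E[W]$ for all $t$, which excludes scattering. In each time direction \eqref{res} gives $E[u]=JE[W]+\frac12\|u_\pm\|_{\dot H^1}^2$. Hence $J=1$ and $u_\pm=0$. The functional $\cF_\kappa$ is invariant under translations and phase rotations, so $\cF_\kappa(\phi(t))\to\cF_\kappa(Q)=0$ as $t\to\pm\infty$. By \eqref{mono}, $\cD\equiv0$. Then $u$ is a ground state, a contradiction.
\end{re}

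\section{The Threshold}\label{S:thr}

\subsection{Consequences of the a priori bounds}

\begin{proof}[Proof of Theorem \ref{T:thr}(i), (ii) and (iv)]
By Theorem \ref{T:bound}(ii) and continuous dependence, any limit of data with $T_+=\infty$ has a solution that is bounded on $[0,T_+)$. By Theorem \ref{T:class},
\begin{equation}\label{closure}
\overline{\{T_+=\infty\}}\subset\cS\cup\cB .
\end{equation}
Since $\cS$ is open, (i) follows.

For (ii), let $u_0\in\cU$ and $T=T_+(u_0)$. As $T_+$ is lower semicontinuous, it suffices to exclude a sequence $u_{0,n}\to u_0$ with $T_+(u_{0,n})>T+2\beta$ for some $\beta>0$. Choose $R$ so large that, for all large $n$, Lemma \ref{L:virial} applies to the solutions $u_n$ at time $t=T+2\beta$. It bounds $\int_T^{T+\beta}\|u_n\|_{\dot H^1}^2\,dt$ uniformly in $n$. So $\|u_n(t_n)\|_{\dot H^1}$ is bounded for some $t_n\in[T,T+\beta]$. By Theorem \ref{T:bound}(i), the $u_n$ are uniformly bounded on $[0,T]$. Then $u$ is bounded on $[0,T)$, contrary to $u_0\in\cU$.

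For (iv), note that scattering solutions have $E\ge0$, while $E[\alpha f]<0$ for large $\alpha$. As $\cS$ is open and contains $0$, the ray $\{\alpha f:\alpha>0\}$ meets the boundary of $\cS$, and hence meets $\cB$. Now let $f\in L^2$, and suppose that $\lambda_J(t_n)\ge c>0$ along some $t_n\to T_+$. Rescale $u(t_n)$ so that its outermost bubble has scale one. The rescaled functions are bounded in $L^2$ by conservation of mass, and a subsequence converges weakly to $e^{i\theta}W$. This is impossible, because $W\notin L^2$.
\end{proof}

\subsection{Instability of the bubbles}

In the rest of the paper, $\|\cdot\|$ denotes the norm of the energy space or of its dual. Let $U(t)$ be the flow of the linearized equation
\[
iv_t+\Delta v+|x|^{d-4}W^2(2v+\bar v)=0 .
\]
The Hessian of $E$ at $W$ has exactly one negative direction, and $U(t)$ has a real unstable eigenvalue. For $d=3$ these facts are \cite[Propositions 2.4 and 2.5]{CFM}, and for $d=4$ see \cite{DM}.

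By the exponential trichotomy of Lin and Zeng \cite[Theorem 2.2]{LZ}, the unstable space is then one-dimensional. It has a closed invariant complement on which $U(t)$ grows at most polynomially for $t\ge0$. Being one-dimensional and rotation invariant, the unstable space is radial. Thus there are $e_0>0$, $k\ge0$, a radial function $Y$ and a bounded real-linear functional $\pi$ such that
\begin{equation}\label{lin}
\|Y\|=\pi(Y)=1,\qquad \|U(t)v-e^{e_0t}\pi(v)Y\|\lesssim(1+t)^k\|v\|\quad(t\ge0).
\end{equation}

\begin{lemma}\label{L:step}
There are $T_0>0$ and $\eps>0$, with $\Lambda:=e^{e_0T_0}\ge16$, for which the following holds. Suppose that
\[
\|e^{it\Delta}(f-W)\|_{Z([0,T_0])}\le\eps,\qquad \|v\|\le\eps,\qquad \|v\|\le4|\pi(v)| .
\]
Then the solutions $u,u'$ with data $f,f+v$ exist on $[0,T_0]$, and
\[
u'(T_0)-u(T_0)=\Lambda\pi(v)(Y+\varrho)\qtq{with}\|\varrho\|\le\tfrac1{16},\quad|\pi(\varrho)|\le\tfrac1{16}.
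\]
\end{lemma}

\begin{proof}
Let $\beta=(16\|\pi\|)^{-1}\le\frac1{16}$. Using \eqref{lin}, fix $T_0$ so that $\Lambda\ge16$ and
\[
\|U(T_0)v-\Lambda\pi(v)Y\|\le\tfrac18\beta\Lambda\|v\| .
\]
Split $[0,T_0]$ into finitely many intervals on which $\|W\|_Z$ is small, and apply \eqref{tri} and \eqref{kato} on each. For small $\eps$, both solutions exist on $[0,T_0]$ and satisfy
\[
\|u-W\|_Z+\|u'-W\|_Z\lesssim_{T_0}\eps,\qquad \|u'-u\|_X\lesssim_{T_0}\|v\| .
\]
The function $u'-u-U(t)v$ solves the linearized equation with zero data. By \eqref{tri}, its forcing is $O_{T_0}(\eps\|v\|)$ in the norm appearing in \eqref{kato}. So its norm at time $T_0$ is at most $\frac18\beta\Lambda\|v\|$ if $\eps$ is small. The total error is at most $\frac14\beta\Lambda\|v\|\le\beta\Lambda|\pi(v)|$, which means $\|\varrho\|\le\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:thr}(iii)]
Fix $\chi\in C_c^\infty(\R)$ with $\|\pi-\la\chi,\cdot\ra\|\le\frac18$. The constant $C_\chi$ in \eqref{weak} may be taken the same for all the functions $e^{i\theta}\chi$. Fix $\eps_1>0$ with $2C_\chi(T_0\eps_1)^{1/2}<\eps/4$.

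\textbf{Step 1: late times.} For each $u_0\in\cB$, fix parameters as in \eqref{res}. We follow the innermost bubble, setting
\[
\Gamma_tf=e^{i\theta_1(t)}f_{\lambda_1(t)},\qquad \pi_t=\pi\circ\Gamma_t^{-1},\qquad t^+=t+T_0\lambda_1(t)^2 .
\]
For rational $q\ge0$, let $\cB_q$ be the set of $u_0\in\cB$ with $q<T_+$ for which the following hold:
\begin{itemize}
\item[(a)] $t^+<T_+$ and $\|e^{i\tau\Delta}(\Gamma_t^{-1}u(t)-W)\|_{Z([0,T_0])}\le\eps$ for all $t\in[q,T_+)$;
\item[(b)] $\|\pi_{t^+}-\pi_t\|\le\frac18$ for all $t\in[q,T_+)$;
\item[(c)] $\int_q^{T_+}\|y\|_{H^{-1}}^2\,dt\le\eps_1$.
\end{itemize}
We claim that $\cB=\bigcup_q\cB_q$. Condition (c) holds for $q$ near $T_+$ by \eqref{diss}.

For (a), we have $t^+<T_+$ at late times because $\lambda_1/\lambda_{J+1}\to0$. The $Z$ norm is scale invariant, and free waves have finite $Z(\R)$ norm. We estimate the terms of \eqref{res} separately. An outer bubble contributes $\|e^{i\tau\Delta}W\|_{Z([0,T_0\lambda_1^2/\lambda_j^2])}$. The radiation contributes at most $\|e^{i\tau\Delta}u_+\|_{Z([t,\infty))}$ or $\|e^{i\tau\Delta}u^*\|_{Z([0,T_0\lambda_1^2])}$. All of these tend to $0$, as does the contribution of the remainder.

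For (b), apply \eqref{weak} between $t$ and $t^+$, with $\sigma=\sigma_j(t)\ge\sigma_1(t)$. By \eqref{diss}, each of the $J$ bubbles at time $t$ is matched by a bubble at time $t^+$ with asymptotically the same scale and phase. This accounts for all $J$ bubbles at time $t^+$. Hence $\lambda_1(t^+)/\lambda_1(t)\to1$ and $e^{i(\theta_1(t^+)-\theta_1(t))}\to1$. The symmetries act strongly continuously on the dual space, so (b) follows.

\textbf{Step 2: a cone condition.} Let $u_0,u_0'\in\cB_q$ and $v=u'-u$, and let $\Gamma_t,\pi_t,t^+$ be those of $u$. We claim that the inequalities
\begin{equation}\label{cone}
0<\|v(t)\|\le\eps,\qquad \|v(t)\|\le4|\pi_t(v(t))|
\end{equation}
cannot both hold at $t=q$.

Suppose that they hold at some $t\ge q$, and put $\gamma=\Lambda\pi_t(v(t))$. By (a) and Lemma \ref{L:step}, $u'$ exists up to time $t^+$, and $v(t^+)=\gamma\,\Gamma_t(Y+\varrho)$. Together with (b), this gives
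\[
\|v(t^+)\|\le2|\gamma|,\qquad |\pi_{t^+}(v(t^+))|\ge\tfrac12|\gamma|\ge8|\pi_t(v(t))| .
\]
So the second inequality in \eqref{cone} holds at $t^+$, and the unstable component has grown by a factor of at least $8$.

If \eqref{cone} held at $q$, we could therefore iterate until we reached a time $t$ at which \eqref{cone} holds and $\|v(t^+)\|>\eps$. At that time $|\gamma|>\eps/2$. The function $w=\Gamma_t^{-1}(v(t^+)-v(t))$ satisfies $|\pi(w)|\ge\frac78|\gamma|$ and $\|w\|\le3|\gamma|$. Hence
\[
|\la\chi,w\ra|\ge\tfrac12|\gamma|>\tfrac14\eps .
\]
On the other hand, \eqref{weak} and (c), applied to both $u$ and $u'$, give $|\la\chi,w\ra|\le2C_\chi(T_0\eps_1)^{1/2}<\frac14\eps$. This contradiction proves the claim.

\textbf{Step 3: the covering.} Let $\Phi$ be the time-$q$ map, which is a diffeomorphism, and let $u_0\in\cB_q$. Suppose $u_0'-u_0$ is small, nonzero, and nearly parallel to $D\Phi(u_0)^{-1}\Gamma_qY$. Then $v(q)$ satisfies \eqref{cone}, so $u_0'\notin\cB_q$.

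Fix a countable dense set of unit vectors. For each $u_0\in\cB_q$ we can thus choose $e$ in this set and $n\in\mathbb N$ such that
\[
|(u_0'-u_0,e)_{\dot H^1}|\le n\|\Pi_{e^\perp}(u_0'-u_0)\|\qtq{whenever}u_0'\in\cB_q,\quad\|u_0'-u_0\|<\tfrac1n .
\]
Here $\Pi_{e^\perp}$ is the orthogonal projection onto $e^\perp$. Group the points of $\cB_q$ according to $(e,n)$, and cut each group into countably many pieces of diameter less than $\frac1n$. Each piece is the graph of an $n$-Lipschitz function on a subset of $e^\perp$, and this function extends to all of $e^\perp$. This gives the required covering of $\cB$.

A Lipschitz hypersurface is closed and nowhere dense, so $\cB$ is meager. Such a hypersurface meets each line nearly parallel to $e$ at most once. A Gaussian measure of full support has a Cameron--Martin direction nearly parallel to $e$, and its conditional measures on lines in that direction have no atoms. So the hypersurface is a null set.

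Finally, the data that neither scatter nor blow up in finite time form the set $\cB\cap\{T_+=\infty\}$. By \eqref{closure} and the openness of $\cS$, the closure of this set lies in $\cB$, which has empty interior by Baire's theorem. The complement of that closure is the required open dense set.
\end{proof}

\end{document}
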